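\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsfonts,amsmath}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}^2}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\K}{\mathcal K}
\newcommand{\Ha}{\mathcal H^2}
\newcommand{\one}{\mathbf 1}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\res}{\llcorner}
\renewcommand{\phi}{\varphi}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example}{Example}

\begin{document}

\title[Optimality of the Kelvin cell]{Optimality of the Kelvin cell among lattice tilings with fourteen neighbours}
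\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Kelvin's curved truncated octahedron is the unique set of least perimeter and given volume among the lattice tiles of $\R^3$ with fourteen neighbours, which is the smallest possible number. The same holds among all tiles with the adjacencies of a parallelohedron. The lattice is arbitrary, and no convexity, symmetry or smoothness is assumed. We reduce the problem, by a calibration and Steiner symmetrization, to an anisotropic two-phase problem in a box. Then we classify the minimizers of the latter through their Gauss map, and we single out Kelvin's surface by a reflection argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical question in the calculus of variations is how to divide space into cells of given volume with interfaces of least area. In the plane the answer is the hexagonal tessellation, by a theorem of Hales \cite{hales}. In $\R^3$, Kelvin \cite{kelvin} proposed the tiling by the translates of a single cell $\K$ along the body-centered cubic (BCC) lattice. This cell has six planar four-sided faces and eight slightly curved hexagonal faces. The latter are minimal surfaces, and all faces meet at $120^\circ$. Weaire and Phelan \cite{wp} found a better partition, which however uses two different cells.

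Kelvin's cell is still expected to be optimal among \emph{lattice tilings}, that is, to solve
\begin{equation}\label{iso}
\inf\Big\{\frac{\Per(D)}{|D|^{2/3}}\ :\ D\text{ is a fundamental domain of a lattice }G\subset\R^3\Big\}.
\end{equation}
Minimizers for a fixed lattice were obtained by Choe \cite{choe}. Cesaroni and Novaga \cite{cn} proved that \eqref{iso} has a solution, and that solutions are bounded. Cesaroni, Fragal\`a and Novaga \cite{cfn} extended the existence theory to nonlocal perimeters, and pointed out that the optimal cell had been identified only in the plane. The optimality of $\K$ in \eqref{iso} is stated as an open question in \cite[Section 4]{cn}.

The strongest results so far concern convex tiles, that is, parallelohedra. Hales and Song \cite{hs} and, independently, Cesaroni and Novaga \cite{cn2} have shown that the best one is the flat truncated octahedron, whose quotient is $5.3147\ldots$; see \cite{ns} for dimension four. This is a finite-dimensional problem, and it does not include $\K$, whose quotient is
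\[
\kappa:=\Per(\K)/|\K|^{2/3}\approx5.306.
\]
For curved cells, Kusner and Sullivan \cite{ks} constructed $\K$ by minimizing area within its own symmetry class.

In this paper we remove both convexity and symmetry, and we keep only the combinatorial structure of parallelohedra. We say that a fundamental domain $D$ for $G$ is a \emph{curved parallelohedron} if it has finite perimeter and there are linearly independent vectors $v_1,v_2,v_3$ such that the set
\begin{equation}\label{V}
\V=\big\{\pm v_1,\ \pm v_2,\ \pm v_3,\ \tfrac12(\pm v_1\pm v_2\pm v_3)\big\}
\end{equation}
generates $G$, and $D$ shares a face of positive area with $D+g$ only if $g\in\V$ (see Definition \ref{def:faces}). Our main result is the following.

\begin{theorem}\label{main}
Let $G$ be any lattice in $\R^3$, and let $D$ be a curved parallelohedron for $G$. Then
\[
\Per(D)\ge\kappa\,|D|^{2/3}.
\]
Equality holds if and only if, up to a similarity and a negligible set, $G$ is the BCC lattice and $D$ is the Kelvin cell.
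\end{theorem}

The assumption can be replaced by a simple count. We call \emph{neighbours} of a bounded fundamental domain $D$ the translates $D+g$, $g\in G\setminus\{0\}$, whose closure meets $\overline D$.

\begin{theorem}\label{fourteen}
Every bounded fundamental domain of a lattice in $\R^3$ has at least fourteen neighbours. Among those of given volume with exactly fourteen neighbours, the Kelvin cell is the unique minimizer of the perimeter, up to isometries and negligible sets.
\end{theorem}

The special role of the number fourteen goes back to Kelvin \cite{kelvin2}. We stress that we do not solve \eqref{iso} in full: a tile which beats $\K$, if there is one, must have further faces besides those in \eqref{V}.

Let us describe the proof. We colour the cells black and white, according to the index two sublattice generated by $v_1,v_2,v_3$. Then we subtract from the area a null Lagrangian, in the spirit of the paired calibrations of Lawlor and Morgan \cite{lm} and Brakke \cite{brakke}. This disposes of the faces between cells of the same colour, and leaves an anisotropic perimeter of the black region. The calibration is aligned with the Gram--Schmidt frame of the $v_k$, so that three Steiner symmetrizations turn the lattice into a rectangular one. Steiner symmetrization was applied to convex planar tilings in \cite{cfn,cfn2}.

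We are left with a nonconvex problem for a surface in a box of unknown shape. A degree argument for the Gauss map, modelled on the theory of triply periodic minimal surfaces \cite{meeks}, places the optimal surface in a two-parameter family of minimal hexagons. These are described by a quadratic differential, as in the classical method of Schwarz. Their boundary curves differ from Kelvin's only by a factor $1/|\zeta-z|$ in the length element, where the parameter $z$ ranges in the unit disc. This allows us to show that the box can be optimal only if $z=0$. The area of $\K$ is never computed, and the proof needs no computer assistance.

\smallskip
The paper is organized as follows. Section \ref{sec:lat} contains the definitions and the combinatorial part of Theorem \ref{fourteen}. In Section \ref{sec:rel} we derive the relaxed problem, and in Section \ref{sec:hex} we solve it. In Section \ref{sec:uniq} we prove uniqueness and conclude the proofs.

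\section{Lattices, fundamental domains and neighbours}\label{sec:lat}

A \emph{lattice} is a discrete subgroup $G\subset\R^3$ of rank three. A measurable set $D$ is a \emph{fundamental domain} for $G$ if the sets $D+g$, $g\in G$, form a partition of $\R^3$ up to negligible sets. For sets of finite perimeter we refer to \cite{afp}; $\partial^*$ is the reduced boundary and $\nu$ the outer unit normal.

\begin{definition}\label{def:faces}
The \emph{faces} of a fundamental domain $D$ of finite perimeter are the sets $F_g=\partial^*D\cap\partial^*(D+g)$, $g\in G\setminus\{0\}$. We say that $D$ is a \emph{curved parallelohedron} if $G$ is generated by a set $\V$ of the form \eqref{V} and $\Ha(F_g)=0$ for all $g\notin\V$.
\end{definition}

\begin{example}
(i) Every parallelohedron, with its face-to-face tiling, is an affine image of a Voronoi cell, whose facet vectors lie in a set of the form \eqref{V}, see \cite{cs}. So it satisfies the definition, and so do its images under bi-Lipschitz maps which carry the tiling equivariantly to another lattice tiling.

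(ii) For the BCC lattice $\Z^3\cup(\Z^3+\frac12\one)$, where $\one=(1,1,1)$, every fundamental domain of finite perimeter and diameter less than $\sqrt2$ satisfies the definition. The truncated octahedron has diameter $\sqrt5/2$.
\end{example}

\begin{proposition}\label{prop:14}
Let $D$ be a bounded fundamental domain for $G$, and let
$\V=\{g\in G\setminus\{0\}:\overline D\cap(\overline D+g)\ne\emptyset\}$.
If $\#\V\le14$, then $\V$ has the form \eqref{V} and generates $G$.
\end{proposition}

\begin{proof}
The sets $\overline D+g$ form a locally finite closed cover of the connected space $\R^3$, so $\V$ generates $G$. Let $Y$ be the simplicial complex whose simplices are the subsets of $G$ with all differences of distinct elements in $\V$. A periodic partition of unity, subordinate to the translates of a small neighbourhood of $\overline D$, gives an equivariant map $\rho:\R^3\to Y$. Let $\iota:Y\to\R^3$ be the identity on vertices and affine on simplices. For every continuous equivariant $j:Y\to Y$, the map $\iota\circ j\circ\rho$ differs from the identity by a periodic function, hence it is onto.

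Taking $j=\mathrm{id}$, we see that the nondegenerate tetrahedra with all edges in $\V$ cover almost all of $\R^3$. Fix one of them. After a linear change of coordinates, its twelve edge vectors form the set $R$ of permutations of $(\pm1,\pm1,0)$. Let $G_0$ be the lattice generated by $R$. Then either $\V=R$ or $\V=R\cup\{\pm w\}$.

Suppose that $\V=R$, or that $w\notin G_0$. Then every simplex with an edge $\pm w$ lies on a line. Moreover, a triangle with edges in $R$ belongs to exactly one tetrahedron with edges in $R$. So each such tetrahedron can be collapsed, equivariantly, through one of its faces. This gives a map $j$ for which $\iota\circ j\circ\rho$ has negligible image, a contradiction.

Hence $w\in G_0=G$. The tetrahedra with edges in $R$ now miss the octahedral holes of $G_0$. Thus there is a nondegenerate tetrahedron with vertices $0,w,r,r'$, whose edges other than $w$ are in $R$. As a sum of two elements of $R$, the vector $w$ is equivalent under the symmetries of $R$ to $(2,2,0)$, $(2,1,1)$ or $(2,0,0)$. In the first case $r=r'=w/2$, and in the second $r+r'=w$; both contradict nondegeneracy. So we may take $w=(2,0,0)$, and \eqref{V} holds with $v_1=w$, $v_2=(0,1,1)$, $v_3=(0,1,-1)$.
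\end{proof}

\section{A relaxed isoperimetric problem}\label{sec:rel}

Throughout, $\{i,j,k\}=\{1,2,3\}$. A function on $\R^3$ is \emph{unconditional} if it is even in each variable. We set
\[
O=\{\nu\in\Sp:\nu_k\ge0\ \ \forall k\},\qquad
\Delta=\{\nu\in\Sp:\nu_k\ge\tfrac12\ \ \forall k\}.
\]
The triangle $\Delta$ is bounded by three circular arcs $\Delta_k=\Delta\cap\{\nu_k=\frac12\}$, which meet at angles $\arccos\frac13$. The vertex $V_k$ opposite to $\Delta_k$ has $k$-th coordinate $1/\sqrt2$. We denote by $\Delta^\circ$ the interior of $\Delta$.

\subsection{The anisotropy}
Let $\psi$ be the support function of
\[
W=\Big\{\xi\in\R^3:\ \sum_k\big(|\xi_k|+\tfrac12\big)^2\le1\Big\}.
\]
It is an unconditional norm. We write $\xi=\nabla\psi$, and we use on $O$ the coordinates
\[
\nu(\theta,t)=\sqrt{1-t^2}\,n(\theta)+te_3,\qquad n(\theta)=(\cos\theta,\sin\theta,0).
\]
The side $\Delta_3$ is given by $t=\frac12$ and $\theta_0\le\theta\le\frac\pi2-\theta_0$, where $\sin\theta_0=1/\sqrt3$.

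\begin{lemma}\label{lem:psi}
The map $\xi$ is Lipschitz on $\Sp$, and
\begin{equation}\label{psi}
\frac{\sqrt2-1}2\,|\nu_k|\le\psi(\nu)\le1-\frac12\big(|\nu_1|+|\nu_2|+|\nu_3|\big)\qquad\forall\nu\in\Sp.
\end{equation}
On $\Delta$ the second inequality is an equality, and $\xi=\nu-\frac12\one$. Moreover
\begin{equation}\label{edge}
\xi(\nu(\theta,t))=\tfrac{\sqrt3}2\,n(\theta)-\big(\tfrac12,\tfrac12,0\big)\qquad\text{if }\theta_0\le\theta\le\tfrac\pi2-\theta_0,\quad 0\le t\le\tfrac12.
\end{equation}
\end{lemma}

\begin{proof}
The set $W$ is the intersection of the eight unit balls centered at $\frac12(\pm1,\pm1,\pm1)$. It is a strictly convex curved octahedron, with vertices $\pm\frac{\sqrt2-1}2e_k$. This gives the first inequality. The second follows from $\sum_k(|\xi_k|+\frac12)|\nu_k|\le1$ for $\xi\in W$.

The vector $\xi(\nu)$ is the point of $\partial W$ where $\nu$ is an outer normal. At a point $\xi$ of the face in the positive octant, the normal is $\xi+\frac12\one\in\Delta$. At the point \eqref{edge}, which lies on an edge, the normal cone is spanned by $\frac{\sqrt3}2n(\theta)\pm\frac12e_3$. On the normal cones of the vertices $\xi$ is constant. So $\xi$ is continuous and piecewise smooth.
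\end{proof}

\subsection{Odd sets and symmetrization}

\begin{definition}
A set $A\subset\R^3$ of locally finite perimeter is \emph{odd} for a basis $v_1,v_2,v_3$ if, up to negligible sets,
\[
A+v_k=A\quad\forall k,\qquad A+\tfrac12(v_1+v_2+v_3)=\R^3\setminus A.
\]
For a norm $\Phi$, we denote by $\Per_\Phi(A)$ the integral of $\Phi(\nu)$ over $\partial^*A$ in the torus $\R^3/\bigoplus_k\Z v_k$.

Given $a\in(0,+\infty)^3$ with $a_1a_2a_3=1$, we let $\A_a$ be the class of odd sets for the basis $(a_ke_k)$. A set $A\in\A_a$ is \emph{monotone} if $\chi_A$ is unconditional, and nonincreasing in each variable on the box $Q=\prod_k[0,a_k/2]$.
\end{definition}

\begin{remark}\label{rem:mono}
A monotone set $A\in\A_a$ is symmetric in the \emph{mirrors} $\{x_k\in\frac{a_k}2\Z\}$, and the point reflection in the center of $Q$ exchanges it with its complement. For the natural representative of $A$, the set $\Gamma_A=\partial A\cap Q^\circ$ is a Lipschitz graph in the direction $\one$. It passes through the center, and its normal lies in $O$. It is connected, because it divides the simply connected set $Q^\circ$ into two connected parts. No two points $x,y\in\overline{\Gamma_A}$ satisfy $x_k<y_k$ for all $k$. Finally, $\Per_\Phi(A)=8\int_{\Gamma_A}\Phi(\nu)\,d\Ha$ for every unconditional norm $\Phi$.
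\end{remark}

\begin{lemma}\label{lem:steiner}
Let $A$ be odd for a basis $v_k=a_ke_k+\sum_{l<k}c_{lk}e_l$, with $a_k>0$ and $a_1a_2a_3=1$. Steiner symmetrization in the directions $e_1,e_2,e_3$, in this order, transforms $A$ into a monotone set of $\A_a$. None of the three steps increases $\Per_\Phi$, for any unconditional norm $\Phi$.
\end{lemma}

\begin{proof}
For $y\in e_1^\perp$, let $\ell(y)\in[0,a_1]$ be the measure of $A$ in one period of the line $y+\R e_1$. The symmetral is
\[
A^s=\{y+x_1e_1:\ \mathrm{dist}(x_1,a_1\Z)<\ell(y)/2\}.
\]
Let $v_2',v_3'$ be the projections of $v_2,v_3$ on $e_1^\perp$. Then $\ell$ has periods $v_2',v_3'$, and $\ell(y+\frac12(v_2'+v_3'))=a_1-\ell(y)$. Hence $A^s$ is odd for the basis $a_1e_1,v_2',v_3'$.

The inequality is proved as in the Euclidean case \cite{ccf}. Let $D'$ be the derivative in $y$. Projecting the measure $(|D_1\chi_A|,D'\chi_A)$ along $e_1$, we obtain a measure $(\lambda,D\ell)$. We have $\lambda\ge2\chi_{\{0<\ell<a_1\}}dy$, since a nontrivial subset of a circle has perimeter at least two. As $\Phi$ is sublinear and unconditional,
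\[
\Per_\Phi(A)\ge\int\Phi\big(2\chi_{\{0<\ell<a_1\}}dy,\,D\ell\big)=\Per_\Phi(A^s).
\]
Now $v_2'=a_2e_2$, so we can repeat the argument in the direction $e_2$, and then in the direction $e_3$. Each step preserves the symmetry and monotonicity gained in the previous ones.
\end{proof}

\subsection{The calibration}
We consider the relaxed problem
\begin{equation}\label{rel}
m:=\min\big\{\E_\psi(a,A):\ a_1a_2a_3=1,\ A\in\A_a\big\},\qquad
\E_\Phi(a,A):=\sum_k\frac1{a_k}+\Per_\Phi(A).
\end{equation}
The minimum exists by the direct method, since the first term confines $a$ to a compact set. Testing with $a=\one$ and $A=\{\sum_k\mathrm{dist}(x_k,\Z)<\frac34\}$, we get
\begin{equation}\label{gap}
m\le3+\frac{3\sqrt3}2\Big(1-\frac{\sqrt3}2\Big)<3.35<3\cdot2^{1/6}.
\end{equation}

\begin{proposition}\label{prop:cal}
Let $D$ be a curved parallelohedron with $|D|=\frac12$. Choose orthonormal coordinates in which $v_k=a_ke_k+\sum_{l<k}c_{lk}e_l$ with $a_k>0$. Let $\Lambda=\bigoplus_k\Z v_k$ and $A=D+\Lambda$. Then
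\[
\Per(D)\ge\sum_k\frac1{a_k}+\Per_\psi(A)\ge m.
\]
\end{proposition}

\begin{proof}
The lattice $\Lambda$ has index two in $G$. So $A$ is odd, and the torus $T=\R^3/\Lambda$ has volume $a_1a_2a_3=1$. Let $L$ be the linear map with $Lv_k=e_k$. It is triangular, with trace $\sum_k1/a_k$. Define $U(x)=Lg$ for $x\in D+g$.

The translates of $D$ form a Caccioppoli partition of every ball, and the jumps $[U]$ across the union $J$ of its interfaces are bounded. By \cite[Section 4.4]{afp}, applied to truncations of $U$, we have $U\in BV_{\rm loc}$ and $DU=[U]\otimes\nu\,\Ha\res J$. Since $U(x)-Lx$ is periodic, the integral of $\operatorname{div}U$ over $T$ equals $\operatorname{tr}L$. The torus contains two cells and each interface bounds two cells, so the area of $J$ in $T$ is $\Per(D)$. Therefore
\begin{equation}\label{cal}
\Per(D)-\sum_k\frac1{a_k}=\int_{J/\Lambda}\big(1-[U]\cdot\nu\big)\,d\Ha.
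\end{equation}
On $J\setminus\partial^*A$ the jump is one of the vectors $\pm e_k$, so the integrand is nonnegative. On $\partial^*A$ the jump is one of the vectors $\frac12(\pm1,\pm1,\pm1)$, so the integrand is at least $\psi(\nu)$ by \eqref{psi}. This proves the first inequality. The second follows from Lemma \ref{lem:steiner}.
\end{proof}

\section{Solution of the relaxed problem}\label{sec:hex}

In this section we fix a vector $\bar a$ which is optimal in \eqref{rel}. We show that $\bar a=\one$, and we identify an optimal set.

\subsection{Regularized problems}
Fix a smooth unconditional function $\phi$ on $\Sp$, whose support meets $O$ only inside $\Delta^\circ$, and extend it one-homogeneously. The choice $\phi=0$ would suffice until Section \ref{sec:uniq}. By Lemma \ref{lem:psi}, $\psi+t\phi$ is a norm for small $|t|$.

Let $\rho_h$ be a smooth probability density on $SO(3)$, which depends only on the rotation angle and is supported on angles less than $h^{-2}$. For large integers $h$, set
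\[
\psi_h(\nu)=\int_{SO(3)}\Big(\psi+\frac\phi h\Big)(R\nu)\,\rho_h(R)\,dR+\frac{|\nu|}{h^2},\qquad\xi_h=\nabla\psi_h.
\]
Then $\psi_h$ is a smooth, uniformly elliptic, unconditional norm. On $\Sp$ the maps $\xi_h$ are equi-Lipschitz, and
\begin{equation}\label{approx}
|\psi_h-\psi-\phi/h|\le Ch^{-2},\qquad\xi_h\to\xi\ \text{ uniformly and in }W^{1,1}.
\end{equation}

Let $(a^h,A_h)$ minimize $\E_{\psi_h}(a,A)+|a-\bar a|^2$. By Lemma \ref{lem:steiner} we can take $A_h$ monotone. Comparison with a minimizer of \eqref{rel} gives
\begin{equation}\label{conv}
a^h\to\bar a,\qquad\E_\psi(a^h,A_h)\to m.
\end{equation}
Up to a subsequence, $A_h$ converges in $L^1_{\rm loc}$ to a monotone set $A_\infty$. By lower semicontinuity, $(\bar a,A_\infty)$ solves \eqref{rel}.

Any perturbation of $A_h$ in a small ball can be extended to an odd set, so $A_h$ locally minimizes the $\psi_h$-perimeter. In $\R^3$, local minimizers of a smooth uniformly elliptic perimeter have smooth boundary \cite{ass}. Hence $\Sigma_h=\partial A_h$ is a smooth surface, on which $\xi_h(\nu)$ has zero tangential divergence.

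From now on we place the origin at the center of the box. Thus $Q_h=\prod_k[-b^h_k,b^h_k]$ with $b^h=a^h/4$, and $Q=\prod_k[-b_k,b_k]$ with $b=\bar a/4$. We set $S_h=\Sigma_h\cap Q_h$.

\begin{remark}\label{rem:lam}
It cannot happen that, along a subsequence, the projection of $S_h$ along some $e_k$ covers the corresponding face of $Q_h$ up to an infinitesimal area. Indeed, \eqref{psi} and \eqref{conv} would give
\[
m\ge\frac1{\bar a_i}+\frac1{\bar a_j}+\frac{\sqrt2}{\bar a_k}\ge3\cdot2^{1/6},
\]
against \eqref{gap}.
\end{remark}

\begin{lemma}\label{lem:degree}
For large $h$, the Gauss map $\nu:S_h\to O$ is a double covering, branched only at the origin, and its fibers are the pairs $\{x,-x\}$. Moreover, $\nu_k(x)=0$ if and only if $|x_k|=b_k^h$.
\end{lemma}

\begin{proof}
By symmetry, $\nu_k=0$ on the mirrors orthogonal to $e_k$. So $\Sigma_h$ meets mirrors orthogonally and avoids the corners of $Q_h$. In particular $S_h=\overline{\Gamma_{A_h}}$ is connected.

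Locally $\Sigma_h$ is the graph of a solution of an elliptic equation without lower order terms. By the Hartman--Wintner theorem \cite{hw}, on each component of $\Sigma_h$ the Gauss map is either constant or an orientation reversing branched covering, whose branch points are the flat points. A plane which is orthogonal to all the mirrors it meets is parallel to a coordinate plane, and this is excluded by Remark \ref{rem:lam}. Every component contains a reflected copy of $S_h$, so the second alternative always holds.

In particular $\nu$ is an open map. Since $\nu_k\ge0$ in the slab $|x_k|<b^h_k$, we have $\nu_k>0$ there. By reflection, $\nu_k<0$ in the adjacent slabs. Hence, in the torus, $\nu^{-1}(O)=S_h$. Moreover, $\nu^{-1}(e_k)$ consists of the points of $S_h$ on the four edges of $Q_h$ parallel to $e_k$.

At such a point the local degree is one, because the set $\{\nu_i\nu_j=0\}$ consists nearby of exactly four arcs. An edge contains one such point if its endpoints lie on different sides of $\Sigma_h$, and none otherwise. So the degree of $\nu$ is the number of edges parallel to $e_k$ which are cut by $S_h$, and this number is the same for each $k$.

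On the corners of $Q_h$, $\chi_{A_h}$ is a monotone Boolean function which takes different values at opposite corners. Such a function either depends on one variable only, or is the majority function. The numbers of cut edges are $(4,0,0)$, up to order, in the first case, and $(2,2,2)$ in the second. So the degree is two. Finally, $x\mapsto-x$ preserves $S_h$ and $\nu$, and it fixes only the point $0\in S_h$.
\end{proof}

Let $p_h=\nu(0)$. The inverse of the Gauss map is a smooth two-valued map $\pm X_h$ on $O\setminus\{p_h\}$, which changes sign along a loop around $p_h$. Since $\nu\cdot dX_h=0$, we have $X_h=\nabla u_h$, where $u_h$ is the one-homogeneous extension of $X_h(\nu)\cdot\nu$. The vanishing of the tangential divergence of $\xi_h$ says that the vector-valued $1$-form $X_h\times d\xi_h$ is closed. To sum up,
\begin{equation}\label{Xh}
d(X_h\times d\xi_h)=0,\qquad|X_{h,k}|\le b_k^h,\qquad|X_{h,k}|=b^h_k\ \text{ on }\{\nu_k=0\}.
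\end{equation}

\subsection{Passage to the limit}
Up to a subsequence, $p_h\to p\in O$. By a diagonal argument we may also assume that, locally in $O\setminus\{p\}$, the branches of $u_h$ converge uniformly to Lipschitz functions $\pm u$. Then $X_h\to X=\nabla u$ weakly$^*$ in $L^\infty$. If $p\in\Delta^\circ$, then $X$ changes sign around $p$. Otherwise it has a single-valued branch on $\Delta^\circ$.

\begin{lemma}\label{lem:limit}
The map $X$ is harmonic in $\Delta^\circ\setminus\{p\}$, and each of its values there is a limit of points of $S_h$. Near every point of $\Delta_k$, with finitely many exceptions, $X_k$ has the constant boundary value $b_k$ or $-b_k$.
\end{lemma}

\begin{proof}
By \eqref{approx} and \eqref{Xh}, the form $X\times d\xi$ is weakly closed. In $\Delta^\circ$ we have $d\xi=d\nu$, and
\[
d(X\times d\nu)=(\Delta_{\Sp}u+2u)\,\nu\,d\mathrm{area}.
\]
So $\Delta_{\Sp}u+2u=0$, that is, $u$ is harmonic in the cone over $\Delta^\circ\setminus\{p\}$. Its derivatives $X_k$ are zero-homogeneous harmonic functions, hence they are harmonic on the sphere.

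Given $\nu\in\Delta^\circ\setminus\{p\}$, let $\nu^h$ minimize $u_h-u+|\cdot-\nu|^2$ in a small closed disc around $\nu$. Then $\nu^h\to\nu$ and $X_h(\nu^h)\to X(\nu)$.

For the last statement we take $k=3$. Let $I\subset(\theta_0,\frac\pi2-\theta_0)$ be a compact interval which does not contain the longitude of $p$ (no restriction is needed if $p=e_3$). We work in the strip $\theta\in I$, $0\le t\le t_1$, with $t_1$ slightly larger than $\frac12$, and we choose the branch with $X_{h,3}=b^h_3$ at $t=0$. For $\eta\in C_c^\infty(I)$ set
\[
f_h(t)=\int_I\eta n\cdot(X_h\times\partial_\theta\xi_h)\,d\theta.
\]
By \eqref{Xh},
\[
f_h'(t)=-\int_I(\eta n)'\cdot(X_h\times\partial_t\xi_h)\,d\theta.
\]
So the $f_h$ are equi-Lipschitz. By \eqref{edge} and \eqref{approx}, $f_h'\to0$ in $L^1(0,\frac12)$. Hence their limit $f$ is continuous, and constant on $[0,\frac12]$.

At $t=0$, by symmetry, $\partial_\theta\xi_h=r_h(\theta)\,n'(\theta)$ for a scalar function $r_h$. By \eqref{edge}, $r_h\to\sqrt3/2$ weakly. Thus $f(0)=-\frac{\sqrt3}2b_3\int_I\eta\,d\theta$. For $t>\frac12$ we have instead
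\[
f(t)=-\sqrt{1-t^2}\int_I\eta\,X_3(\theta,t)\,d\theta.
\]
We conclude that $X_3(\cdot,t)\to b_3$ weakly as $t\downarrow\frac12$. A bounded harmonic function has nontangential limits almost everywhere, and it extends by reflection across any arc on which they are constant. The statement follows.
\end{proof}

\subsection{A family of minimal hexagons}
Let $N$ be a conformal map of the unit disc onto $\Delta^\circ$, which sends $0$ to $\one/\sqrt3$ and the cube roots of unity to the vertices. The permutations of the coordinates act on the disc as the six symmetries of these roots. The map $N$ is regular across the open sides. At distance $r$ from a root, $|N_\zeta|$ is comparable to $r^{\delta-1}$, where $\delta=\frac1\pi\arccos\frac13\in(0,1)$.

We regard $X$ as a function of the variable $\zeta$ in the disc, and we set $q=X_\zeta\cdot N_\zeta$. The differential of $X$ with respect to $\nu$ is a symmetric and trace free endomorphism of the tangent plane. Hence
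\begin{equation}\label{weier}
X_\zeta=q\,\frac{N_{\bar\zeta}}{|N_\zeta|^2}.
\end{equation}
The function $q$ is holomorphic, because $X_{\zeta\bar\zeta}=0$ and $N_{\zeta\bar\zeta}$ is parallel to $N$.

\begin{lemma}\label{lem:hopf}
We have $p=N(z)$ for some $|z|<1$. The differential $q\,d\zeta^2$ is real along the unit circle, and for some constant $\gamma\ne0$
\begin{equation}\label{q}
q^2=\frac{\gamma}{(\zeta^3-1)^2(\zeta-z)(1-\bar z\zeta)}.
\end{equation}
\end{lemma}

\begin{proof}
Since $N_k^2\le\frac12$, by \eqref{weier} the quantities $|X_\zeta|$, $|\partial_\zeta X_k|$ and $|q|/|N_\zeta|$ are comparable, for each $k$. Where $X_k$ extends by reflection across $\Delta_k$, the same formula shows that $q$ and $X$ extend too. Along the side, the derivatives of $X$ and $N$ are both orthogonal to $N$ and to $e_k$, hence they are parallel. This means that $q\,d\zeta^2$ is real there. By reflection, $q^2d\zeta^4$ extends holomorphically to the Riemann sphere minus finitely many points.

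Let $r$ be the distance from a vertex, or from an exceptional point of Lemma \ref{lem:limit}. We apply the gradient estimate for bounded harmonic functions to the reflection of $X_k$, where $\Delta_k$ is the nearest side. This gives $|X_\zeta|\le C/r$.

At a vertex we get $|q|\le Cr^{\delta-2}$, so $q$ has at most a simple pole. At an exceptional point $\zeta_0$ of an open side, $q$ also has at most a simple pole. If it had one, then $X=2\operatorname{Re}(v\log(\zeta-\zeta_0))+O(1)$ with $v\cdot v=0$ and $v\ne0$. Then $\operatorname{Re}v\ne0$, and $X$ would be unbounded. So there are no exceptional points in the open sides.

Suppose that $p\notin\Delta^\circ$. Then $q\,d\zeta^2$ is a quadratic differential on the sphere with at most three simple poles, hence $q=0$. So $X$ is constant, and it is a corner $y$ of $Q$. By Lemma \ref{lem:limit}, there are points $\pm y^h\in S_h$ converging to $\pm y$. By Remark \ref{rem:mono} the coordinates of $y$ do not all have the same sign, so we may assume that $y=(b_1,b_2,-b_3)$. By monotonicity, every vertical segment of $Q_h$ with $|x_1|<y_1^h$ and $|x_2|<y^h_2$ starts in $\overline{A_h}$ and ends outside the interior of $A_h$. So it meets $S_h$, and this contradicts Remark \ref{rem:lam}.

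Thus $p=N(z)$. As a function of $\sqrt{\zeta-z}$, the map $X$ is bounded, harmonic and odd, so it extends by $0$ at $z$. It follows that $q^2d\zeta^4$ has at most simple poles at $z$ and $1/\bar z$, and at most double poles at the three roots. A nonzero quartic differential on the sphere has degree $-8$, and this forces \eqref{q}. If $\gamma=0$ then $X\equiv0$, against the boundary values.
\end{proof}

By \eqref{weier} and \eqref{q}, $X$ is a minimal immersion of the double cover of the disc branched at $z$, with normal $N$. Near the vertices $|X_\zeta|\le Cr^{-\delta}$, so $X$ is continuous up to the boundary. We denote by $H$ the image of the open double cover. It is a hexagon, symmetric about the origin, with one side on each face of $Q$.

\begin{lemma}\label{lem:embedded}
The immersion $X$ is injective, and $H=\Gamma_{A_\infty}$.
\end{lemma}

\begin{proof}
By the maximum principle, $H\subset Q^\circ$. The points of $H$ are limits of points of $S_h$, so $H\subset\Gamma_{A_\infty}$ by monotonicity. The set $H$ is open in this graph, because $N\cdot\one>0$. It is closed in it, because $X$ maps the boundary to $\partial Q$. By connectedness, $H=\Gamma_{A_\infty}$.

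Now a point of $H$ determines its normal, and hence $\zeta$. Since $X(\zeta)\ne-X(\zeta)$ unless $X(\zeta)=0$, and the origin corresponds only to $\zeta=z$, the map is injective.
\end{proof}

\subsection{Optimality conditions}
We write $\int_k$ for the integral, with respect to arc length, over one of the two sides of $H$ lying over $\Delta_k$. Along this side, we let $(n_i,n_j)=\frac2{\sqrt3}(N_i,N_j)$. This is the unit normal of the side within its face. We define
\begin{equation}\label{ab}
\alpha_k=\int_in_j+\int_jn_i,\qquad
\beta_k=\int_k\sqrt3+\int_in_k+\int_jn_k.
\end{equation}

\begin{lemma}\label{lem:stress}
We have $\bar a_k=2\alpha_k$ for each $k$, and $\alpha_1\beta_1=\alpha_2\beta_2=\alpha_3\beta_3$.
\end{lemma}

\begin{proof}
Along the boundary $\zeta=e^{\mathrm it}$ we have $X_t=\lambda N_t$, where
\begin{equation}\label{lambda}
\lambda\,|N_t|^2=2q\,\zeta_t^2.
\end{equation}
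By \eqref{q}, the real function $\lambda$ does not vanish on the sides, and it changes sign at each vertex. On $\Delta_i\cup\Delta_j$ the function $N_k$ increases up to the vertex $V_k$, and then it decreases. Therefore $X_k$ is strictly monotone along the two consecutive sides of $H$ which join the faces $x_k=\pm b_k$. On these sides $|dX_k|$ equals $n_j\,ds$ and $n_i\,ds$, respectively. Hence $\bar a_k/2=2b_k=\alpha_k$.

Next we deform $(\bar a,A_\infty)$ by diagonal linear maps of determinant one. Such a map divides both $1/a_k$ and the $k$-th component of $\nu\,d\Ha$ by its $k$-th entry. By minimality, the numbers
\[
T_k=\frac1{\bar a_k}+8\int_H\xi_k\nu_k\,d\Ha
\]
are equal. We now compute $T_i+T_j$.

The form $\omega=\xi_i\,dX_j-\xi_j\,dX_i$ is closed on $H$, since it is a component of $\xi\times dX$, up to sign. It vanishes along the sides over $\Delta_i$, where $\xi_i=0$ and $dX_i=0$, and likewise along those over $\Delta_j$. On the two sides over $\Delta_k$ we have
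\[
\omega=\pm\tfrac12\big(\sqrt3-n_i-n_j\big)\,ds,
\]
with opposite signs because $\omega$ is closed. Moreover, $dX_k\wedge\omega=\pm(\xi_i\nu_i+\xi_j\nu_j)\,d\Ha$, and the last bracket is positive. We apply Stokes' theorem to $X_k\,\omega$; the vertices give no contribution, as $|X_\zeta|\le Cr^{-\delta}$. We obtain
\[
\int_H(\xi_i\nu_i+\xi_j\nu_j)\,d\Ha=b_k\int_k\big(\sqrt3-n_i-n_j\big).
\]
Since $1/\bar a_i+1/\bar a_j=\bar a_k(\bar a_i+\bar a_j)$, it follows that
\[
T_i+T_j=4\alpha_k\Big(\alpha_i+\alpha_j+\int_k\big(\sqrt3-n_i-n_j\big)\Big)=4\alpha_k\beta_k.\qedhere
\]
\end{proof}

The next lemma is the point where Kelvin's hexagon is selected.

\begin{lemma}\label{lem:center}
We have $z=0$.
\end{lemma}

\begin{proof}
On the unit circle $|1-\bar z\zeta|=|\zeta-z|$. By \eqref{q} and \eqref{lambda}, the length element of $\partial H$ is
\begin{equation}\label{ds}
ds=\frac{d\mu(\zeta)}{|\zeta-z|},\qquad d\mu=\frac{2|\gamma|^{1/2}\,dt}{|\zeta^3-1|\,|N_t|}.
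\end{equation}
The finite measure $\mu$ is invariant under the six symmetries.

We divide the circle into six arcs $C_{ij}$, where $C_{ij}$ corresponds to the half of $\Delta_i$ adjacent to $V_j$. On this arc $N_j\ge N_k\ge N_i$. We identify the six arcs with one another by the symmetries, and we let $w_{ij}$ be the restriction of $1/|\zeta-z|$ to $C_{ij}$. On $C_{ij}$ we have $n_j=c$ and $n_k=s$, for two functions which do not depend on $i,j$ and satisfy
\begin{equation}\label{cs}
\frac1{\sqrt3}\le s\le c\le\sqrt{\frac23}.
\end{equation}
With this notation, \eqref{ab} becomes
\begin{align*}
\alpha_3&=\int\big(s\,w_{13}+c\,w_{12}+s\,w_{23}+c\,w_{21}\big)\,d\mu,\\
\alpha_1&=\int\big(s\,w_{31}+c\,w_{32}+s\,w_{21}+c\,w_{23}\big)\,d\mu,\\
\beta_3&=\int\big(\sqrt3\,(w_{31}+w_{32})+c\,w_{13}+s\,w_{12}+c\,w_{23}+s\,w_{21}\big)\,d\mu,\\
\beta_1&=\int\big(\sqrt3\,(w_{13}+w_{12})+c\,w_{31}+s\,w_{32}+c\,w_{21}+s\,w_{23}\big)\,d\mu.
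\end{align*}

Suppose that $z\ne0$. After permuting the coordinates, we have $p_3\ge p_2\ge p_1$ and $p_3>p_1$. Of two points which are symmetric in an axis of the disc, the one on the same side as $z$ is closer to $z$. The transpositions $(12)$ and $(23)$ therefore give
\begin{equation}\label{order}
w_{13}\ge w_{23},\qquad w_{12}\ge w_{21},\qquad w_{21}\ge w_{31}.
\end{equation}
The transposition $(13)$ gives
\[
d_1:=w_{13}-w_{31}>0,\qquad d_2:=w_{12}-w_{32}\ge0,\qquad d_3:=w_{23}-w_{21}\ge0.
\]
By \eqref{order}, $d_1\ge d_3$. Using also \eqref{cs}, we obtain first
\[
\alpha_3-\alpha_1=\int\big(s\,d_1+c\,d_2-(c-s)\,d_3\big)\,d\mu\ge\int(2s-c)\,d_1\,d\mu>0.
\]
Second,
\begin{align*}
2(\alpha_3-\alpha_1)+\beta_3-\beta_1
&=\int\big((2s+c-\sqrt3)\,d_1+(2c+s-\sqrt3)\,d_2-(c-s)\,d_3\big)\,d\mu\\
&\ge\int(3s-\sqrt3)\,d_1\,d\mu\ge0.
\end{align*}
Third,
\[
\beta_3-2\alpha_1=\int\big(c\,(w_{13}-w_{23})+s\,(w_{12}-w_{21})+(\sqrt3-2c)\,w_{32}+(\sqrt3-2s)\,w_{31}\big)\,d\mu>0.
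\]
These three inequalities yield
\[
\alpha_3\beta_3-\alpha_1\beta_1=(\alpha_3-\alpha_1)\beta_3+\alpha_1(\beta_3-\beta_1)\ge(\alpha_3-\alpha_1)(\beta_3-2\alpha_1)>0,
\]
which contradicts Lemma \ref{lem:stress}.
\end{proof}

\subsection{The Kelvin cell}
Since $z=0$, the $\alpha_k$ are equal by \eqref{ds}, and so $\bar a=\one$. The argument of $\gamma$ in \eqref{q} is fixed by the reality of $q\,d\zeta^2$ along the circle, and its modulus is fixed by $\alpha_k=\frac12$. Hence \eqref{weier} and $X(0)=0$ determine $H$ uniquely. We denote by $K\in\A_\one$ the monotone set with $\Gamma_K=H$. We have proved the following statement.

\begin{proposition}\label{prop:relaxed}
The only optimal vector in \eqref{rel} is $a=\one$, and the set $K$ is optimal. For every choice of $\phi$, the sets $A_h$ converge to $K$.
\end{proposition}

By uniqueness, $K$ is invariant under permutations of the coordinates. The two terms of $\alpha_k$ are equal, so the vertices of $H$ are midpoints of edges of $Q$. By Remark \ref{rem:mono}, the side on the top face joins $(-\frac14,0,\frac14)$ to $(0,-\frac14,\frac14)$, and both horizontal coordinates are monotone along it.

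We go back to the original coordinates, in which $Q=[0,\frac12]^3$, and we set
\[
\K=K\cap\big(-\tfrac12,\tfrac12\big)^3.
\]
Since $K$ is odd, $\K$ is a fundamental domain for the BCC lattice. It is bounded by eight copies of $H$, and by six planar faces contained in the squares $\{|x_k|=\frac12,\ |x_i|,|x_j|\le\frac14\}$. As $\nu_k=\frac12$ along the corresponding sides of $H$, all dihedral angles are $120^\circ$. The cell does not touch the edges of the cube, so it has exactly fourteen neighbours, given by \eqref{V} with $v_k=e_k$.

For $D=\K$, the integrand in \eqref{cal} vanishes on the planar faces. On the hexagons it equals $\psi(\nu)$, because the normal of $H$ lies in $\Delta$. Therefore
\begin{equation}\label{perK}
|\K|=\tfrac12,\qquad\Per(\K)=m.
\end{equation}
In particular, by Proposition \ref{prop:cal}, $\K$ has least area among the cells with the symmetries and the combinatorics of the truncated octahedron. It is the cell of \cite{kelvin,ks}.

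\section{Proofs of Theorems \ref{main} and \ref{fourteen}}\label{sec:uniq}

The inequality in Theorem \ref{main} follows from Proposition \ref{prop:cal} and \eqref{perK}. For the equality case we need to know all the \emph{optimal sets}, that is, the sets $A\in\A_\one$ with $\E_\psi(\one,A)=m$. Given such a set, let $\mu_A$ be the image of $\Ha\res\partial^*A$, in one period, under the map $(|\nu_1|,|\nu_2|,|\nu_3|)$.

\subsection{Uniqueness in the relaxed problem}

\begin{lemma}\label{lem:measure}
Every optimal set $A$ satisfies $\mu_A=\mu_K$.
\end{lemma}

\begin{proof}
We compare $(a^h,A_h)$ with $(\one,A)$. By \eqref{approx},
\[
\E_\psi(a^h,A_h)+\frac1h\int_{\partial A_h}\phi(\nu)\,d\Ha\le m+\frac1h\int\phi\,d\mu_A+Ch^{-2},
\]
where the integral over $\partial A_h$ is taken in one period. The first term is at least $m$, so
\[
\limsup_h\int_{\partial A_h}\phi(\nu)\,d\Ha\le\int\phi\,d\mu_A.
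\]
On the other hand, $A_h\to K$ and $\Per_\psi(A_h)\to\Per_\psi(K)$. The lower semicontinuity of $\Per_{\psi+t\phi}$, for a small $t>0$, then gives $\int\phi\,d\mu_K\le\int\phi\,d\mu_A$.

Since $\phi$ can be replaced by $-\phi$, the two measures agree on $\Delta^\circ$. The measure $\mu_K$ is concentrated on $\Delta^\circ$, and the positive function $\psi$ has the same integral with respect to both. So they agree everywhere.
\end{proof}

\begin{lemma}\label{lem:monounique}
The only monotone optimal set is $K$.
\end{lemma}

\begin{proof}
We begin with a remark. Let $B$ be an optimal set whose normal lies in $\Delta$ almost everywhere in $Q^\circ$. We have $\psi(\nu)\le1-\frac12\one\cdot\nu$ on $\Sp$, with equality on $\Delta$. The integral of $\one\cdot\nu$ does not change under compact perturbations. Hence $B$ locally minimizes the Euclidean perimeter in $Q^\circ$, and its boundary there is an analytic minimal surface.

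Let $A$ be monotone and optimal, and place the origin at the center of $Q$. By Lemma \ref{lem:measure}, the remark applies to $A$. The surface $\Gamma_A$ contains no planar piece, as $\mu_K$ has no atoms. It is symmetric about the origin, so the origin is a flat point. Its Gauss map is open, so $\nu(0)\in\Delta^\circ$, and the density of $\mu_A$ is unbounded near $\nu(0)$. By \eqref{weier} and \eqref{q}, the density of $\mu_K$ is locally bounded in $\Delta^\circ\setminus\{\one/\sqrt3\}$. We infer that $\Gamma_A$ and $H$ are tangent at the origin.

Let $P$ be the projection of $Q^\circ$ on $\one^\perp$. The chord of $Q$ over a point $y\in P$ meets $A$ in an initial segment, possibly empty. Let $f(y)$ be the height at which this segment ends, and define $f_K$ in the same way. Both functions are odd and Lipschitz.

Suppose that $f-f_K$ does not vanish identically near $0$. It solves a linear elliptic equation there, and it vanishes at $0$ together with its gradient. By \cite{hw}, a neighbourhood of $0$ splits into at least four sectors on which its sign alternates. By the Jordan curve theorem, two sectors of the same sign lie in different components of $\{f\ne f_K\}$. Let $\Omega$ be one of these two components; note that $-\Omega$ has the opposite sign.

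We exchange $f$ and $f_K$ on $\Omega\cup(-\Omega)$, and we extend the two resulting sets by reflection. They belong to $\A_\one$, and their energies add up to $2m$. So both are optimal, and by the initial remark their boundaries are analytic near $0$. But each of them agrees with $\Gamma_A$ over one sector and with $H$ over another, a contradiction.

Thus $\Gamma_A$ and $H$ coincide near $0$. Since they are connected and analytic, $\Gamma_A=H$.
\end{proof}

\begin{proposition}\label{prop:unique}
Every optimal set is a translate of $K$.
\end{proposition}

\begin{proof}
The three successive symmetrals of an optimal set are optimal, and the last one is $K$ by Lemma \ref{lem:monounique}. So it is enough to prove the following claim: if $B$ is optimal and its symmetral in a direction $e_k$ is a translate of $K$, then so is $B$. We adapt the argument of \cite{ccf}.

By Lemma \ref{lem:measure}, $B$ and $K$ have the same Euclidean perimeter, and $|\nu_k|\ge\frac12$ almost everywhere on $\partial^*B$. Let $\ell$ be the length of the sections of $B$, as in Lemma \ref{lem:steiner}. For each of the points of $\partial^*B$ in one period of the line over $y\in e_k^\perp$, let $g_l(y)=\nu'/|\nu_k|$, where $\nu'$ is the projection of $\nu$ on $e_k^\perp$. By the area formula, $\nabla\ell=-\sum_lg_l$ and
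\[
\int\sum_l\sqrt{1+|g_l|^2}\,dy=\int_{\{0<\ell<1\}}\sqrt{4+|\nabla\ell|^2}\,dy.
\]
Hence almost every nontrivial section is a single arc, say with midpoint $c(y)\in\R/\Z$, and $g_1=g_2=-\nabla\ell/2$. The function
\[
M(y)=\int_0^1\chi_B(y+te_k)\,e^{2\pi\mathrm it}\,dt=\frac1\pi\,e^{2\pi\mathrm ic}\sin\pi\ell
\]
belongs to $W^{1,1}$, and
\[
\nabla M=-e^{2\pi\mathrm i(c+\ell/2)}g_1-e^{2\pi\mathrm i(c-\ell/2)}g_2=e^{2\pi\mathrm ic}\cos(\pi\ell)\,\nabla\ell.
\]
Up to a translation, $\ell$ is the same function as for $K$. So it is Lipschitz, and $\{0<\ell<1\}$ is connected, being a two-dimensional torus minus two disjoint closed discs. On this set $M/\sin\pi\ell$ has zero gradient. Therefore $c$ is constant, which proves the claim.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
It remains to consider a curved parallelohedron $D$ with $|D|=\frac12$ and $\Per(D)=m$. By Propositions \ref{prop:cal} and \ref{prop:relaxed}, and by Lemma \ref{lem:steiner}, we have $|v_1|=a_1=1$. The order of the $v_k$ is arbitrary, so they are three unit vectors spanning a unit volume. Hence they are orthonormal, and $G$ is the BCC lattice.

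The set $A=D+\Z^3$ is optimal. By Proposition \ref{prop:unique} we may assume, after a translation, that $A=K$. All the estimates of the integrand in \eqref{cal} must be equalities. This gives $[U]_k=\frac12\operatorname{sgn}\nu_k$ on $\partial K$, and $[U]=\nu\in\{\pm e_1,\pm e_2,\pm e_3\}$ on the other interfaces. Thus
\[
DU_k=\tfrac12(\operatorname{sgn}\nu_k)\,\nu\,\Ha\res\partial K+e_k\,\Ha\res M_k,
\]
where $M_k$ is the union of the interfaces with jump $\pm e_k$. The same formula holds for the function $U^\K$ associated with $\K$, with the union $M_k^\K$ of the planar faces orthogonal to $e_k$ in place of $M_k$.

It follows that $U_k-U_k^\K$ is a periodic step function of $x_k$ alone. A negative jump would require a whole plane to be contained in $M_k^\K$, up to a negligible set, and this is not the case. So the function is nondecreasing and periodic, hence constant. We conclude that $D$ is a translate of $\K$.
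\end{proof}

\begin{proof}[Proof of Theorem \ref{fourteen}]
By Proposition \ref{prop:14}, a bounded fundamental domain has at least fourteen neighbours. If it has exactly fourteen and its perimeter is finite, it is a curved parallelohedron, so Theorem \ref{main} applies. The Kelvin cell has exactly fourteen neighbours.
\end{proof}

\begin{remark}
The proof of Proposition \ref{prop:cal} gives some information on arbitrary lattice tilings. Let $D$ be any fundamental domain of finite perimeter, and let $\V$ be any set of the form \eqref{V} which generates $G$. On a face with $g\notin\V$, the integrand in \eqref{cal} is at least $\psi(\nu)-|Lg|$. Hence
\[
\Per(D)+\sum_{g\in G\setminus(\V\cup\{0\})}|Lg|\,\Ha(F_g)\ge\kappa\,|D|^{2/3}.
\]
By Theorem \ref{fourteen}, either $\K$ solves \eqref{iso} or every solution has at least sixteen neighbours. It remains open whether the second alternative can be excluded, and whether an analogue of Theorem \ref{main} holds for the nonlocal perimeters of \cite{cfn}.
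\end{remark}

\end{document}
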